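\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\allowdisplaybreaks

\begin{document}

\title[Solutions with arbitrary limit shape]{Solutions with arbitrary limit shape for the nonlinear Schr\"odinger equation in $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to rotations, all the concentration patterns of the problem
$$-\Delta u+V(x)u=u^p,\quad u>0\quad\text{in }\R^N,\qquad u\in H^1(\R^N),$$
where $N\ge3$, $1<p<\frac{N+2}{N-2}$, and $V$ is a bounded positive potential with
$$V(x)=1+\frac a{|x|^m}+O\Big(\frac1{|x|^{m+\sigma}}\Big)\quad\text{as }|x|\to\infty$$
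in the $C^1$ sense, for some $a,m,\sigma>0$. No symmetry or smallness is assumed. We prove that \emph{every} probability measure on $\R^N$ is the limit, after dilations and rotations, of the distribution of the bumps of $k$-bump solutions as $k\to\infty$. For radial $V$ no rotations are needed. Moreover, the number of solutions with energy below $E$ grows faster than any power of $E$, and radial potentials have positive solutions without any symmetry.
\end{abstract}

\maketitle

\section{Introduction}

We study the solutions with large energy of
\begin{equation}\label{P}
\begin{cases}
-\Delta u+V(x)u=u^p,\quad u>0\quad\text{in }\R^N,\\
u\in H^1(\R^N),
\end{cases}
\end{equation}
where $N\ge3$, $1<p<\frac{N+2}{N-2}$, $V\in L^\infty(\R^N)$ and $\inf V>0$. They are the profiles of standing waves of the focusing Schr\"odinger equation, and they are the nonzero critical points of
$$I(u)=\frac12\int_{\R^N}\big(|\nabla u|^2+Vu^2\big)-\frac1{p+1}\int_{\R^N}u_+^{p+1}.$$
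We suppose that $V$ has a positive limit at infinity, normalized to be $1$. The equation $-\Delta U+U=U^p$ has exactly one positive radial solution $U\in H^1(\R^N)$. It is decreasing, it satisfies
\begin{equation}\label{U}
r^{\frac{N-1}2}e^rU(r)\to c>0,\qquad U'(r)/U(r)\to-1\qquad\text{as }r\to\infty,
\end{equation}
and the kernel of $-\Delta+1-pU^{p-1}$ in $H^1$ is spanned by $\partial_1U,\dots,\partial_NU$; see \cite{K,NT}. A translate of $U$ is called a \emph{bump}.

When $V$ lies above its limit there is no least energy solution \cite{L}, but there may be many solutions with several bumps. Wei and Yan \cite{WY} considered radial potentials with
\begin{equation}\label{WY}
V(x)=1+\frac a{|x|^m}+O\Big(\frac1{|x|^{m+\sigma}}\Big),\qquad a,\sigma>0,\quad m>1,
\end{equation}
and found, for all large $k$, a solution with $k$ bumps on a circle of radius comparable to $k\ln k$. These ring solutions survive without symmetry if $\min\{1,\frac{p-1}2\}m>2$ and $\sigma>2$. This is due to del Pino, Wei and Yao \cite{DWY} in the plane, and to He, Liu, Wang and Wu \cite{HLWW} for $N\ge3$. For slowly decaying potentials that are uniformly close to a constant, infinitely many solutions were obtained in \cite{CPS,AW}.

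Duan and Musso \cite{DM} asked which other concentration structures \eqref{P} admits, and produced one made of two nearby parallel rings. Further examples are the superpositions of rings in \cite{GMPY}, the bumps on a Clifford torus in \cite{SW}, and the bumps spread over a sphere in \cite{MP}. Each of these patterns is highly symmetric, and each has its own construction and its own assumptions on $V$. The aim of this paper is to find all the patterns that occur on the macroscopic scale. It turns out that there is no restriction on them.

We write $\hat y=y/|y|$, and $C$ denotes constants independent of $k$. Weak convergence of measures is tested on bounded continuous functions.

\subsection{Main result and scheme of the proof}

We assume that there are $a,m,\sigma>0$ such that, for large $|x|$,
\begin{equation}\label{H}
V=1+\frac a{|x|^m}+V_1+V_2,\qquad |\nabla V_1|+|V_2|\le\frac C{|x|^{m+1+\sigma}},\tag{H}
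\end{equation}
where $V_1$ is $C^1$ and tends to $0$ at infinity. Thus \eqref{H} holds if the expansion \eqref{WY} can be differentiated once, and also if $\sigma>1$ in \eqref{WY}. Every $m>0$ is allowed, and \eqref{H} is weaker than the conditions in \cite{DWY,HLWW}.

\begin{theorem}\label{main}
Assume \eqref{H}, and let $\nu$ be any Borel probability measure on $\R^N$. For every sufficiently large integer $k$, problem \eqref{P} has a solution
$$u_k=\sum_{j=1}^kU(\cdot-x_j^k)+\phi_k,$$
and there are $R_k\to\infty$ and $g_k\in SO(N)$, such that as $k\to\infty$
\begin{equation}\label{bumps}
\|\phi_k\|_{L^\infty}+k^{-\frac12}\|\phi_k\|_{H^1}\to0,\qquad \min_j|x^k_j|\to\infty,\qquad\min_{i\ne j}|x^k_i-x^k_j|\to\infty,
\end{equation}
and
\begin{equation}\label{limit}
\frac1k\sum_{j=1}^k\delta_{g_k^{-1}x^k_j/R_k}\rightharpoonup\nu .
\end{equation}
If $V$ is radial, we can take $g_k=\mathrm{Id}$.
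\end{theorem}

By \eqref{bumps}, the probability densities proportional to $u_k^2(R_kg_k\,\cdot)$ also converge to $\nu$. So the mass may concentrate on a knot, on a surface of any genus, on a Cantor set or at a single point, and it may fill an open set with any density.

\begin{corollary}\label{cor}
Assume \eqref{H}.
\begin{itemize}
\item[(i)] For every $q\in\mathbb N$ and all large $E$, problem \eqref{P} has at least $E^q$ solutions with $I(u)\le E$, no two of which differ by an isometry of $\R^N$.
\item[(ii)] If $V$ is radial, then for all large $k$ there is a $k$-bump solution of \eqref{P} which is invariant under no isometry except the identity.
\end{itemize}
\end{corollary}

\begin{remark}
For smooth $V$ with bounded gradient, every solution satisfies $\int u^2\nabla V=0$. This seems to forbid $\nu=\delta_P$ with $P\ne0$. In our solutions the identity is restored by a vanishing fraction of the bumps, placed at distance $o(R_k)$ from the origin, where $|\nabla V|$ is much larger. The proof does not cover $N=2$, nor remainders in \eqref{WY} with $\sigma\le1$ and no control of the gradient.
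\end{remark}

Bumps attract each other, while the potential pushes them outwards. A long chain of bumps therefore behaves like an inextensible string hanging in the field of
$$w(y)=|y|^{-m}.$$
We place the bumps along nets of such strings. The following language covers these nets and all their approximations.

A \emph{transfer map} is a $C^1$ map $\Phi(y,T)=(Y,S)$, defined on an $SO(N)$-invariant open subset of $\R^N\times\R^N$, which commutes with rotations and satisfies $Y\wedge S=y\wedge T$. It gives the position and the tension at the end of a string in terms of those at its beginning. The main example is the time-one map $\Phi^{l,\rho}$ of
\begin{equation}\label{ode}
y'=l\,\hat T,\qquad T'=\rho\,\nabla w(y),\qquad y\ne0,\quad T\neq0,
\end{equation}
which describes a string of length $l\ge0$ and mass $\rho\ge0$.

Take a finite oriented graph, possibly with multiple edges, in which the edge $e$ goes from $e^-$ to $e^+$. Assign a transfer map $\Phi_e$ to each edge and a mass $M_v\ge0$ to each vertex. For $\mathbf s=((y_v)_v,(T_e)_e)$, put $(Y_e,S_e)=\Phi_e(y_{e^-},T_e)$ and
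\begin{equation}\label{B}
\mathcal B(\mathbf s)=\Big(\big(Y_e-y_{e^+}\big)_e,\ \Big(\sum_{e^-=v}T_e-\sum_{e^+=v}S_e-M_v\nabla w(y_v)\Big)_v\Big).
\end{equation}
An \emph{equilibrium} is a zero of $\mathcal B$. It is \emph{non-degenerate} if the points $y_v$ span $\R^N$ and
$$\ker D\mathcal B(\mathbf s)=\{\Xi\mathbf s:\ \Xi\in\mathfrak{so}(N)\}.$$
A \emph{net} $\mathcal N$ is an equilibrium with all $M_v=0$ and $\Phi_e=\Phi^{l_e,l_e}$, $l_e>0$. Each edge then traces a smooth arc of length $l_e$ in $\R^N\setminus\{0\}$. We denote by $\nu_{\mathcal N}$ the arclength measure on these arcs, normalized to have mass one. The net is \emph{admissible} if it is non-degenerate, the arcs form an embedding of the graph, and any two arcs leaving a vertex make an angle larger than $60^\circ$. The angle condition ensures that only consecutive bumps interact at leading order.

The proof has two parts. First, every admissible net carries $k$-bump solutions for all large $k$. The difficulty is that the errors in the interaction of two bumps can be much larger than the force of the potential on one bump. We write these errors as fluxes, so that they only perturb the tensions. Second, the measures $\nu_{\mathcal N}$ are dense among all probability measures. Here we construct an explicit equilibrium with almost all its mass near one point, and we tie several of them together without disturbing the equilibrium.

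Several ingredients come from earlier work. Chains of bumps along straight edges of balanced networks were used for constant potentials in \cite{Ma,MPW,AMPW}; there the solutions have infinite energy or change sign. The reduction with an unbounded number of bumps follows \cite{LNW,WY,AW}. The passage from the reduced equations to an ODE, and the variational treatment of rotations, were introduced for one ring in \cite{DWY}; see also \cite{HLWW}. Flexes and stress forms are taken from the theory of tensegrities \cite{CW}.

\medskip
\noindent\textbf{Plan of the paper.}
In Section \ref{s2} we deduce Theorem \ref{main} and Corollary \ref{cor} from two propositions. Section \ref{s3} contains auxiliary lemmas. The two propositions are proved in Sections \ref{s4} and \ref{s5}.

\section{Proof of Theorem \ref{main}}\label{s2}

We begin with the geometric statement, whose proof is postponed to Section \ref{s4}.

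\begin{proposition}\label{dense}
Every Borel probability measure on $\R^N$ is a weak limit of measures $\nu_{\mathcal N}$ of admissible nets. There are admissible nets with arbitrarily many edges whose two ends have valence three.
\end{proposition}

Next we describe the reduction. Define
$$\Psi(|x|)=\int_{\R^N}U^p(y)U(y-x)\,dy,\qquad a_0=\frac a2\int_{\R^N}U^2 .$$
Given a large real number $n$, Lemma \ref{psi} allows us to choose a large $d$, and then $\tau$ and $R$, so that
\begin{equation}\label{scales}
\tau=-\Psi'(d),\qquad R=nd,\qquad a_0R^{-m}=d\,\tau .
\end{equation}
Then $d=(m+o(1))\ln n$ and $\tau=d^{O(1)}e^{-d}$.

Fix $C_0>1$ and $0<\beta<\frac1{20}$. Consider a simple oriented graph on $\{1,\dots,k\}$, with $k\le C_0n$. We call its edges \emph{bonds}, and write $i\sim j$ if a bond joins $i$ and $j$. Let $\mathbb X$ be the open set of all $\x=(x_1,\dots,x_k)$ such that
\begin{itemize}
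\item[(X1)] $|x_i|>R/C_0$ for all $i$;
\item[(X2)] $\big||x_i-x_j|-d\big|<C_0$ if $i\sim j$, and $|x_i-x_j|>(1+\beta)d$ for all other $i\ne j$;
\item[(X3)] if $|x_i-x_j|\le2d^2$, then a path of at most $C_0d$ bonds joins $i$ and $j$.
\end{itemize}
For $z\in(\R^N)^k$ and a bond $b$, we put $\nabla_bz=z_{b^+}-z_{b^-}$ and
$$\|z\|_{1,1}=\sum_b|\nabla_bz|+\frac1n\sum_i|z_i|,\qquad \|z\|_{1,\infty}=\max_b|\nabla_bz|+\frac1n\max_i|z_i| .$$
The model energy is
$$F_0(\x)=a_0\sum_i|x_i|^{-m}-\sum_b\Psi(|\nabla_b\x|).$$

\begin{proposition}\label{reduction}
There is $\gamma>0$ such that, for large $n$, there is a $C^1$ map $\mathbb X\ni\x\mapsto u_\x\in H^1(\R^N)$ with the following properties.
\begin{itemize}
\item[(a)] The function $\phi=u_\x-\sum_iU(\cdot-x_i)$ satisfies $\|\phi\|_{L^\infty}+k^{-1/2}\|\phi\|_{H^1}\le e^{-\gamma d}$.
\item[(b)] If $\x$ is a critical point of $F(\x):=I(u_\x)$, then $u_\x$ solves \eqref{P}.
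\item[(c)] $|D(F-F_0)(\x)\,\zeta|\le\tau e^{-\gamma d}\|\zeta\|_{1,1}$ for all $\zeta\in(\R^N)^k$.
\end{itemize}
\end{proposition}

This is proved in Section \ref{s5}.

We now fix an admissible net $\mathcal N$, with vertices $y_v$, lengths $l_e$ and system $\mathcal B$. Constants may depend on $\mathcal N$. For large $k$, let $n=k/\sum_el_e$. Divide each edge $e$ into $n_e$ bonds, so that the subdivided graph has exactly $k$ vertices and
\begin{equation}\label{ne}
|n_e-nl_e|\le\sqrt k .
\end{equation}
Everything below is uniform in the choice of the integers $n_e$. By \eqref{scales},
\begin{equation}\label{scaled}
\frac{F_0(Ry)}{d\tau}=\sum_iw(y_i)+\sum_b\mathcal L(n\nabla_by),\qquad \mathcal L(\xi)=-\frac{\Psi(d|\xi|)}{d\tau}.
\end{equation}
Here $\nabla\mathcal L(\xi)=\hat\xi\,\Psi'(d|\xi|)/\Psi'(d)$. Lemma \ref{psi} gives $\Psi'(d+t)/\Psi'(d)\to e^{-t}$ in $C^2_{loc}(\R)$. Hence, on any fixed compact annulus in $\R^N\setminus\{0\}$, the map $\nabla\mathcal L$ has an inverse $\Lambda_d$, and
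\begin{equation}\label{Lambda}
\Lambda_d(T)=\big(1+O(d^{-1})\big)\hat T,\qquad \Lambda_d(T)\to\hat T\quad\text{in }C^2 .
\end{equation}
Also, $|D^3\mathcal L(\xi)|\le Cd^2$ when $|\xi|=1+O(d^{-1})$.

\begin{lemma}\label{discrete}
For large $k$, the function \eqref{scaled} has a critical point $y^*$ with $\frac1k\sum_i\delta_{y_i^*}\rightharpoonup\nu_{\mathcal N}$. For suitable $C_0$ and $\beta$,
$$\x(g,z):=Rg\,(y^*+z/n)\in\mathbb X\qquad\text{for all }g\in SO(N),\quad \|z\|_{1,\infty}\le d^{-3}.$$
\end{lemma}

\begin{proof}
With $T_b=\nabla\mathcal L(n\nabla_by)$, the equations for a critical point are
\begin{equation}\label{scheme}
\nabla_by=\frac1n\Lambda_d(T_b),\qquad \sum_{b^-=i}T_b-\sum_{b^+=i}T_b=\frac1n\nabla w(y_i).
\end{equation}
Along an edge of $\mathcal N$, they consist in applying alternately the transfer maps
$$(y,T)\mapsto\big(y+\tfrac1n\Lambda_d(T),T\big),\qquad (y,T)\mapsto\big(y,T+\tfrac1n\nabla w(y)\big).$$
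So \eqref{scheme} is a system $\mathcal B_k=0$ of the form \eqref{B} on the graph of $\mathcal N$, with $M_v=1/n$. By \eqref{Lambda} and Lemma \ref{euler}, its transfer maps converge in $C^1$ to those of $\mathcal N$. Lemma \ref{persist} gives solutions $\mathbf s_k\to\mathbf s$, where $\mathbf s$ is the equilibrium defining $\mathcal N$. The resulting points $y_i^*$ converge uniformly to the arcs of $\mathcal N$, parametrized by arclength, and the vectors $n\nabla_by^*$ converge uniformly to the unit tangents. This proves the convergence of the measures.

Since $\mathcal N$ is embedded and its angles are positive, we get
\begin{equation}\label{chord}
n|y_i^*-y_j^*|\ge C^{-1}\min\{\operatorname{dist}(i,j),n\},
\end{equation}
where $\operatorname{dist}$ is the distance in the bond graph. If $\operatorname{dist}(i,j)\ge2$ is bounded, the limit points of $n|y_i^*-y_j^*|$ are integers $\ge2$, or numbers $|s\mathbf e-s'\mathbf e'|$. Here $s,s'\ge1$ are integers, and $\mathbf e,\mathbf e'$ are the unit tangents of two arcs leaving a vertex. As $\mathbf e\cdot\mathbf e'<\frac12$,
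$$|s\mathbf e-s'\mathbf e'|^2>s^2+s'^2-ss'\ge1.$$
Hence $n|y^*_i-y^*_j|\ge1+2\beta$ for all unbonded pairs, with some small $\beta>0$. For bonds we have $n|\nabla_by^*|=1+O(d^{-1})$. By \eqref{chord}, adding $z/n$ changes all mutual distances by a factor $1+O(d^{-3})$. Conditions (X1)--(X3) follow.
\end{proof}

The Hessian of $z\mapsto F_0(\x(g,z))/(d\tau)$ at $z=0$ is
$$\mathbf H(z,\zeta)=\sum_bD^2\mathcal L(n\nabla_by^*)(\nabla_bz,\nabla_b\zeta)+\frac1{n^2}\sum_iD^2w(y^*_i)(z_i,\zeta_i).$$
Its kernel contains $\Xi y^*$ for all $\Xi\in\mathfrak{so}(N)$. We work in the space
$$\mathbb E=\Big\{z\in(\R^N)^k:\ \sum_vy_v\wedge z_v=0\Big\},$$
where $v$ runs over the vertices of $\mathcal N$. The map $\Xi\mapsto\sum_vy_v\wedge\Xi y_v$ is invertible, because its pairing with $\Xi$ is a nonzero multiple of $\sum_v|\Xi y_v|^2$. Therefore $\mathbb E$ is a complement of $\mathfrak{so}(N)y'$ whenever each $y'_v$ is close to $y_v$.

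\begin{lemma}\label{inverse}
For large $k$, if $z\in\mathbb E$ and $|\mathbf H(z,\zeta)|\le\eta\|\zeta\|_{1,1}$ for all $\zeta\in\mathbb E$, then $\|z\|_{1,\infty}\le C\eta$.
\end{lemma}

\begin{proof}
Any $\zeta\in(\R^N)^k$ equals $\zeta'+\Xi y^*$, with $\zeta'\in\mathbb E$ and
$$\|\Xi y^*\|_{1,1}\le C|\Xi|\le C\max_v|\zeta_v|\le C\|\zeta\|_{1,1}.$$
So the hypothesis holds for all $\zeta$, with $C\eta$ in place of $\eta$. By the Hahn--Banach theorem,
$$\mathbf H(z,\zeta)=\sum_bG_b\cdot\nabla_b\zeta+\frac1n\sum_if_i\cdot\zeta_i,\qquad |G_b|,|f_i|\le C\eta .$$
Put $\dot y=z/n$ and $\dot T_b=D^2\mathcal L(n\nabla_by^*)\nabla_bz-G_b$. Then
\begin{equation}\label{linscheme}
\nabla_b\dot y=\frac1nD\Lambda_d(T_b)(\dot T_b+G_b),\qquad
\sum_{b^-=i}\dot T_b-\sum_{b^+=i}\dot T_b=\frac1n\big(D^2w(y_i^*)\dot y_i-f_i\big).
\end{equation}
This is the linearization of \eqref{scheme}, with a source $O(\eta/n)$ at each step. The matrices $D\Lambda_d$ and $D^2w$ are bounded.

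Let $\dot{\mathbf s}$ consist of the $\dot y_v$ and of the first $\dot T_b$ on each edge. The discrete Gronwall inequality gives $D\mathcal B_k(\mathbf s_k)\dot{\mathbf s}=O(\eta)$. Now $D\mathcal B_k(\mathbf s_k)\to D\mathcal B(\mathbf s)$, and the limit is injective on $\{\sum_vy_v\wedge\dot y_v=0\}$ by non-degeneracy. Thus $\dot{\mathbf s}=O(\eta)$. By Gronwall's inequality again, all $\dot y_i$ and $\dot T_b$ are $O(\eta)$. The first equation in \eqref{linscheme} then gives $\nabla_bz=O(\eta)$.
\end{proof}

\begin{proposition}\label{critical}
For large $k$, the function $F$ has a critical point $\x(g,z)$ with $g\in SO(N)$ and $\|z\|_{1,\infty}\le d^{-3}$.
\end{proposition}

\begin{proof}
Let $K=\{z\in\mathbb E:\|z\|_{1,\infty}\le d^{-3}\}$. On $SO(N)\times K$ define
$$\mathcal E(g,z)=\frac{F(\x(g,z))}{d\tau}-\frac12\mathbf H(z,z).$$
Proposition \ref{reduction}(c) and Taylor's formula for \eqref{scaled} give
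$$|D_z\mathcal E\,\zeta|\le\big(e^{-\gamma d}+Cd^2\|z\|_{1,\infty}^2\big)\|\zeta\|_{1,1}\le\eta\|\zeta\|_{1,1},\qquad\eta:=Cd^{-4}.$$
Since $K$ is convex, the formula
$$\min_{z'\in K}\big\{\mathcal E(g,z')+\eta\|z-z'\|_{1,1}\big\}$$
extends $\mathcal E$ continuously to $SO(N)\times\mathbb E$, and the extension is $\eta$-Lipschitz in $z$ for $\|\cdot\|_{1,1}$. Mollifying on the group $SO(N)\times\mathbb E$, we obtain smooth functions $\mathcal E_j$ with the same Lipschitz bound. They converge to $\mathcal E$ in $C^1$ on $SO(N)\times\frac12K$.

Each function $\frac12\mathbf H(z,z)+\mathcal E_j$ has a critical point, by the following classical argument (compare \cite{CZ}). By Lemma \ref{inverse}, there are coordinates on $\mathbb E$ in which $\mathbf H(z,z)=|z_+|^2-|z_-|^2$. For large $r$, the negative gradient flow enters the set $SO(N)\times\{|z_\pm|\le r\}$ strictly through $|z_+|=r$, and leaves it strictly through $|z_-|=r$. A ball does not retract onto its boundary. So some forward orbit stays in this compact set, and it accumulates at a critical point $(g_j,z_j)$.

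Lemma \ref{inverse} gives $\|z_j\|_{1,\infty}\le Cd^{-4}\le\frac12d^{-3}$. Letting $j\to\infty$ along a subsequence, we find an interior critical point of $(g,z)\mapsto F(\x(g,z))$. Since $\mathbb E$ is a complement of $\mathfrak{so}(N)(y^*+z/n)$, the map $(g,z)\mapsto\x(g,z)$ is a local diffeomorphism there. Hence $\x(g,z)$ is a critical point of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\nu=\nu_{\mathcal N}$ for an admissible net, then \eqref{bumps} and \eqref{limit} follow from Lemma \ref{discrete} and Propositions \ref{reduction} and \ref{critical}.

In general, Proposition \ref{dense} gives admissible nets $\mathcal N_j$ with $\nu_{\mathcal N_j}\rightharpoonup\nu$. Weak convergence of probability measures is metrizable. It therefore suffices to take the $k$-bump solution carried by $\mathcal N_{j(k)}$, where $j(k)\to\infty$ slowly enough. If $V$ is radial, we replace $u_k$ by the solution $u_k\circ g_k$.
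\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Take an admissible net with more than $2q+2$ edges whose ends have valence three. On $2q+2$ of them, choose $n_e$ freely within $\sqrt k/C$ of $nl_e$, and adjust the total number of points on another edge. This gives at least $C^{-1}k^{q+1}$ choices in \eqref{ne}. Each yields a solution with energy at most $Ck$.

If two of these solutions differ by an isometry, that isometry matches the centers of their bumps up to $o(1)$. By (X2), their bond graphs are then isomorphic. A bond graph determines the lengths of its maximal chains between vertices of valence at least three. This list has bounded size and contains the chosen $n_e$. So each isomorphism class comes from a bounded number of choices. We conclude by taking $k$ comparable to $E$.

(ii) Let $\nu$ consist of $N$ atoms with different weights, placed at a basis of $\R^N$, and take $g_k=\mathrm{Id}$. An isometry preserving $u_k$ preserves $V=(\Delta u_k+u_k^p)/u_k$. It must fix the origin. Otherwise $V$ would be even about two points, hence invariant under a translation, which contradicts \eqref{H}. So the symmetry group $G_k$ of $u_k$ lies in $O(N)$. Any limit of elements of $G_k$ preserves $\nu$, and is therefore the identity. Since $O(N)$ has no small subgroups, $G_k$ is trivial for large $k$.
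\end{proof}

\section{Some useful estimates and lemmas}\label{s3}

\begin{lemma}\label{psi}
For $0\le j\le3$, we have $\Psi^{(j)}(s)/U(s)\to(-1)^j\int_{\R^N}U^pe^{y_1}$ as $s\to\infty$.
\end{lemma}

\begin{proof}
We have $\Psi^{(j)}(s)=\int U^p(y)\,\partial_1^jU(se_1-y)\,dy$. By \eqref{U} and the equation for $U$, the quotient $\partial_1^jU(se_1-y)/U(s)$ tends to $(-1)^je^{y_1}$, and it is bounded by $C(1+|y|)^Ne^{|y|}$. Since $p>1$, dominated convergence applies.
\end{proof}

\begin{lemma}\label{persist}
Let $\mathbf s$ be a non-degenerate equilibrium of $\mathcal B$. Let $\mathcal B_j$ be systems on the same graph such that $M^j_v\to M_v$, and $\Phi^j_e\to\Phi_e$ in $C^1$ near $(y_{e^-},T_e)$. Then, for large $j$, the system $\mathcal B_j$ has a non-degenerate equilibrium $\mathbf s_j$, and $\mathbf s_j\to\mathbf s$.
\end{lemma}

\begin{proof}
For any state, consider the linear map
$$\mathcal M\big((r_e),(f_v)\big)=\sum_vy_v\wedge f_v-\sum_er_e\wedge S_e\in\Lambda^2\R^N .$$
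Since $y\wedge\nabla w(y)=0$ and $Y_e\wedge S_e=y_{e^-}\wedge T_e$, we have $\mathcal M\mathcal B=0$ at every state. Likewise $\mathcal M_j\mathcal B_j=0$.

At $\mathbf s$ the map $\mathcal M$ is onto, because the $y_v$ span $\R^N$. Its kernel $\mathcal K$ contains the range of $D\mathcal B(\mathbf s)$, and a count of dimensions shows that the two are equal. Let $\Pi$ be the orthogonal projection onto $\mathcal K$. The inverse function theorem, on an affine space through $\mathbf s$ complementary to $\ker D\mathcal B(\mathbf s)$, gives $\mathbf s_j\to\mathbf s$ with $\Pi\mathcal B_j(\mathbf s_j)=0$.

For large $j$, the map $\mathcal M_j$ at $\mathbf s_j$ is injective on $\mathcal K^\perp$. Hence $\mathcal B_j(\mathbf s_j)=0$. The kernel of $D\mathcal B_j(\mathbf s_j)$ contains the rotations, and it is no larger by the semicontinuity of the rank.
\end{proof}

\begin{lemma}\label{euler}
Let $\mathcal V$ be a smooth vector field near an orbit segment of duration $l$. Suppose that $\mathcal V_j\to\mathcal V$ in $C^1$ near this segment, that $h_j\to0^+$, and that $N_jh_j\to l$. Then the $N_j$-th iterate of $\mathrm{id}+h_j\mathcal V_j$ converges to the time-$l$ map of $\mathcal V$, in $C^1$ near the initial point. The intermediate iterates converge uniformly to the flow.
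\end{lemma}

\begin{proof}
This is the convergence of Euler's method. Apply the discrete Gronwall inequality first to the iterates and then to their differentials.
\end{proof}

The last lemma is the linear theory for $\x\in\mathbb X$. Let $U_i=U(\cdot-x_i)$ and $W=\sum_iU_i$. Fix a nonzero radial function $0\le\chi\in C_c^\infty(B_1)$, and put $Z_{i\alpha}=(\chi\,\partial_\alpha U)(\cdot-x_i)$. Fix
$$\gamma_0=\tfrac14\min\{p-1,1\},\qquad\theta=\tfrac14\min\{\beta,\gamma_0\},\qquad0<\lambda<\sqrt{\inf V},$$
and define
$$\varpi(x)=\sum_ie^{-(1-\theta)|x-x_i|}+e^{-\sqrt R-\lambda|x|},\qquad\|h\|_*=\|h/\varpi\|_{L^\infty}.$$
By (X2), we have $\varpi\le C$ and $\int\varpi^2\le Ck$.

\begin{lemma}\label{linear}
Let $n$ be large. Let $q$ tend to $0$ at infinity and satisfy $\|q-pW^{p-1}\|_{L^\infty}\le1/d$. For each $h\in H^{-1}$ there is a unique $(\phi,c)\in H^1\times\R^{Nk}$ with
$$-\Delta\phi+(V-q)\phi=h+\sum_{i,\alpha}c_{i\alpha}Z_{i\alpha},\qquad\int\phi Z_{i\alpha}=0\quad\text{for all }i,\alpha.$$
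Moreover, $\|\phi\|_*+\|\nabla\phi\|_*\le C\|h\|_*$.
\end{lemma}

\begin{proof}
By the Fredholm alternative, it suffices to prove the estimate. Outside a fixed ball we have $V-(1-\theta)^2\ge\theta$. Inside that ball the last term of $\varpi$ dominates the others, by (X1). Hence $(-\Delta+V)\varpi\ge2c_1\varpi$ weakly, for some $0<c_1<\inf V$.

Choose $r_0\ge1$ so that $|q|\le c_1$ outside the balls $B_{r_0}(x_i)$. The maximum principle gives
$$\|\phi\|_*\le C\Big(\|h\|_*+\max_i\|\phi\|_{L^\infty(B_{r_0}(x_i))}\Big).$$
Testing the equation with $Z_{i\alpha}$ gives $|c_{i\alpha}|\le C(\|\phi\|_*+\|h\|_*)$.

Suppose that $\|\phi\|_*=1$ and $\|h\|_*\to0$ along a sequence $n\to\infty$. For suitable $i$, a subsequence of $\phi(x_i+\cdot)$ converges locally to an exponentially decaying function $\phi_\infty\ne0$. It satisfies
$$(-\Delta+1-pU^{p-1})\phi_\infty=\sum_\alpha c_\alpha\chi\,\partial_\alpha U,\qquad\int\phi_\infty\,\chi\,\partial_\alpha U=0 .$$
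Testing with $\partial_\alpha U$ gives $c_\alpha=0$. The non-degeneracy of $U$ then gives $\phi_\infty=0$, a contradiction. The bound on $\nabla\phi$ follows from interior estimates on unit balls.
\end{proof}

\section{Proof of Proposition \ref{dense}}\label{s4}

We first work with point masses joined by weightless cables. A \emph{framework} is an equilibrium with $\Phi_e=\Phi^{l_e,0}$, $l_e>0$. Its edges are straight, and we require them to avoid the origin. Put
$$\omega_e=|T_e|/l_e>0,\qquad\mu_v=mM_v|y_v|^{-m-2}\ge0 .$$
The equilibrium equations become
\begin{equation}\label{frame}
\sum_{v'\sim v}\omega_{vv'}(y_v-y_{v'})=\mu_vy_v .
\end{equation}
They are preserved if we apply an invertible linear map to the $y_v$, or multiply $\omega$ and $\mu$ by a common positive constant.

A \emph{flex} is a family $z=(z_v)$ with $\nabla_ez\cdot\nabla_ey=0$ for all $e$. A \emph{self-stress} is a family of numbers $\lambda_e$ with $\sum_e\lambda_e\nabla_ey\cdot\nabla_e\zeta=0$ for all $\zeta$. The \emph{stress form} is
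$$Q(z)=\sum_e\omega_e|\nabla_ez|^2+\sum_v\mu_v\big((m+2)(z_v\cdot\hat y_v)^2-|z_v|^2\big).$$
The second sum equals $\sum_vM_vD^2w(y_v)(z_v,z_v)$. A flex $z$ is \emph{null} if $Q(z,\zeta)=0$ for all flexes $\zeta$. By \eqref{frame}, the rotations $z=\Xi y$ satisfy $Q(z,\zeta)=0$ for every $\zeta$.

\begin{lemma}\label{criterion}
A framework is non-degenerate if its vertices span $\R^N$, its only null flexes are rotations, and its only self-stress is zero.
\end{lemma}

\begin{proof}
Let $(z,\dot T)\in\ker D\mathcal B$. The edge equations say that $z$ is a flex and that $\dot T_e=\omega_e\nabla_ez+\lambda_e\nabla_ey$ for some numbers $\lambda_e$. The vertex equations say that
$$Q(z,\zeta)+\sum_e\lambda_e\nabla_ey\cdot\nabla_e\zeta=0\qquad\text{for all }\zeta.$$
So $z$ is null, and hence $z=\Xi y$. Then $(\lambda_e)$ is a self-stress, so it vanishes, and $\dot T=\Xi T$.
\end{proof}

We may \emph{subdivide} an edge by inserting a vertex of mass zero, keeping the tension. A flex of the new framework is an old flex, extended affinely along the edge, plus a displacement $z^\perp$ of the new vertex normal to the edge. The form $Q$ increases by a positive multiple of $|z^\perp|^2$. In particular, the new null flexes are the affine extensions of the old ones.

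Our tool for removing degeneracies is a ring, which acts as a spring between two points without exerting any force on them. A regular $J$-gon centered at the origin satisfies \eqref{frame} with $\omega=1$ and $\mu=2-2\cos\frac{2\pi}J$. A \emph{ring} is its image under a linear map close to the identity, subdivided at two linearly independent points $X,X'$ interior to different sides. We call these points the \emph{pins}, and we call $(z(X),z(X'))$ the \emph{trace} of $z$.

\begin{lemma}\label{ring}
Let $J\ge5$, and let the linear map be sufficiently close to the identity. Then every $(b,b')\in\R^N\times\R^N$ is the trace of a flex of the ring, and $Q$ is non-degenerate on the flexes with zero trace.

Let $P(b,b')$ be the value of $Q$ at the unique flex with trace $(b,b')$ that is $Q$-orthogonal to those with zero trace. Then $P\ge0$, and $P(b,b')=0$ if and only if
\begin{equation}\label{gram}
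b\cdot X=b'\cdot X'=b\cdot X'+b'\cdot X=0 .
\end{equation}
\end{lemma}

\begin{proof}
Each edge has an end which is not a pin and at which exactly two non-parallel edges meet. So the flex conditions are linearly independent as conditions on the vertices other than the pins. This proves the first claim. The components of $z$ in the plane of the ring and normal to it decouple, and we treat them separately.

A normal component is an unconstrained scalar function $\varphi$, with form $\sum\omega_e(\nabla_e\varphi)^2-\sum\mu_v\varphi_v^2$. Suppose that $\varphi$ has zero trace and is orthogonal to all functions with zero trace. Then it solves a three-term recurrence on each of the two arcs from $X$ to $X'$. By \eqref{frame}, the linear functions on the plane solve this recurrence, so they give all its solutions. A linear function vanishing at $X$ and $X'$ is zero, and hence $\varphi=0$. Any trace is attained by a linear function, and linear functions lie in the kernel of the form. So the normal components contribute nothing to $P$.

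For planar flexes, we claim that $Q\ge0$, with equality only for rotations. This implies the remaining assertions, since the planar solutions of \eqref{gram} are exactly the traces of planar rotations. Subdivision preserves the claim. So does a small linear deformation, because the space of flexes varies continuously and rotations remain null. It is therefore enough to consider the regular polygon $y_j=\varsigma^j\in\mathbb C$, where $\varsigma=e^{2\pi\mathrm i/J}$.

Write $z_j=\sum_{l\in\mathbb Z/J}c_ly_j^l$ and $\tilde c_l=c_l(\varsigma^l-1)/(\varsigma-1)$. The flex conditions read
$$\tilde c_{1+l}+\overline{\tilde c_{1-l}}=0\qquad\text{for all }l.$$
Since $\tilde c_0=0$, they give $c_2=0$. As $\mu=|\varsigma-1|^2$, we obtain
\begin{align*}
\frac{Q(z)}J&=\sum_l\big(|\varsigma^l-1|^2-\mu\big)|c_l|^2+\frac{(m+2)\mu}4\sum_l|c_{1+l}+\overline{c_{1-l}}|^2\\
&\ge\frac{m\mu}2|c_0|^2+\sum_{l\ne0,\pm1}\big(|\varsigma^l-1|^2-\mu\big)|c_l|^2 .
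\end{align*}
Thus $Q\ge0$, and equality forces $c_l=0$ for $l\ne\pm1$. The flex conditions with $l=2$ and $l=0$ then give $c_{-1}=0$ and $c_1\in\mathrm i\R$, so $z$ is a rotation.
\end{proof}

We call a framework \emph{good} if it is embedded and
\begin{itemize}
\item[(G1)] any two edges leaving a vertex make an angle larger than $70^\circ$;
\item[(G2)] if $M_v>0$, then $v$ has valence two, and both its edges make an angle smaller than $10^\circ$ with the hyperplane $y_v^\perp$.
\end{itemize}

\begin{lemma}\label{frameworks}
The measures $\sum_vM_v\delta_{y_v}/\sum_vM_v$ of good non-degenerate frameworks are weakly dense among the probability measures on $\R^N$.
\end{lemma}

\begin{proof}
It suffices to approximate a measure with finitely many atoms $P_1,\dots,P_L$, which are nonzero and span $\R^N$.

\smallskip
\emph{Step 1. One atom.} Let $\varepsilon>0$ be small and $\alpha=\pi/J$. In $\mathbb C\times\R\subset\R^N$ define, for $j\in\mathbb Z/J$,
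\begin{gather*}
A_j=(\varepsilon e^{2\mathrm ij\alpha},1),\qquad B_j=\frac{A_j+A_{j+1}}{2\cos^2\alpha},\\
C_j=(\varepsilon e^{2\mathrm ij\alpha},-\varepsilon),\qquad D_j=\frac{C_j+C_{j+1}}{2\cos^2\alpha}.
\end{gather*}
The \emph{drum} consists of
\begin{itemize}
\item the closed polygon $A_0B_0A_1B_1\cdots$, with $\omega=\varepsilon$;
\item the closed polygon $C_0D_0C_1D_1\cdots$, with $\omega=1$;
\item the \emph{rungs} $A_jC_j$, with $\omega=2\varepsilon\tan^2\alpha/(1+\varepsilon)$.
\end{itemize}
We have
$$B_{j-1}+B_j-2A_j=(0,2\tan^2\alpha),\qquad D_{j-1}+D_j-2C_j=(0,-2\varepsilon\tan^2\alpha).$$
Hence \eqref{frame} holds with
$$\mu_A=\mu_C=0,\qquad\mu_B=2\varepsilon\sin^2\alpha,\qquad\mu_D=2\sin^2\alpha .$$
For fixed $\varepsilon$ and $J\to\infty$, the sides of the polygons become tangent to two horizontal circles around the axis. So the drum is good for large $J$. Moreover,
$$\frac{M_D}{M_B}=\frac1\varepsilon\Big(\frac{|D_0|}{|B_0|}\Big)^{m+2}\le C\varepsilon^{m+1}.$$
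Thus almost all the mass lies near the point $(0,1)$.

\smallskip
\emph{Step 2. Several atoms.} For each $l$, rotate and dilate a drum so that $(0,1)$ goes to $P_l$. Multiply its $\omega$ and $\mu$ so that its total mass is the weight of $P_l$. Let $\varrho_0=\frac12\min_l|P_l|$. For small $\varepsilon$, a thin shell around the sphere $|y|=\varrho_0$ meets only the rungs. Each rung crosses it once, within $1^\circ$ of the radial direction.

We now apply small generic rotations to the drums, independently of each other. This has two effects.

First, the drums become disjoint. Indeed, on two segments avoiding the origin, the pairs of points of equal norm form a set of dimension at most one. The rotations sending one given point to another have codimension $N-1$. So the rotations that make the segments meet form a semialgebraic set of codimension at least $N-2\ge1$.

Second, any three of the points where the rungs cross $|y|=\varrho_0$ become linearly independent. For three points of one drum this is automatic, since they lie on a circle whose plane avoids the origin. In the other cases one of the three points moves independently of the other two. This property persists for all radii in an open interval $\mathcal I\ni\varrho_0$.

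Let $\mathcal D$ be the union of the drums. It is a good framework, its rungs span $\R^N$, and its measure is close to the given one. However, it is degenerate.

\smallskip
\emph{Step 3. Detecting null flexes.} Let $z$ be a null flex of $\mathcal D$ which is not a rotation, extended affinely along the edges. Let $\mathcal I'\subset\mathcal I$ be an open interval. We claim that there is a ring in the shell $\{|y|\in\mathcal I'\}$ such that:
\begin{itemize}
\item it meets $\mathcal D$ exactly at its pins $X,X'$, and its union with $\mathcal D$ is good;
\item $P(z(X),z(X'))>0$.
\end{itemize}

Take $\varrho\in\mathcal I'$ and two different rungs, and let $X_0,X_0'$ be their points of norm $\varrho$. By Step 2, the great circle through $X_0$ and $X_0'$ meets $\mathcal D$ nowhere else. In its plane, consider the regular polygons centered at $0$ that have a given large even number of sides, are symmetric about the bisector of $X_0,X_0'$, and pass through these points. There are two of them, and for at least one the points $X_0,X'_0$ are not vertices. This polygon is $C^1$-close to the circle, so it has the first property. For $X,X'$ on the two rungs near $X_0,X_0'$, apply a linear map close to the identity that sends $X_0,X_0'$ to $X,X'$. The resulting ring also has the first property.

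Suppose that the second property fails for all these rings. By Lemma \ref{ring},
\begin{equation}\label{skew}
z(X)\cdot X=0,\qquad z(X)\cdot X'+z(X')\cdot X=0
\end{equation}
for $X,X'$ in open subsegments of any two different rungs. As $z$ is affine on each rung, this extends to the whole rungs. By polarization, it also holds when $X$ and $X'$ lie on the same rung.

The rungs span $\R^N$. So \eqref{skew} shows that every linear relation among points of the rungs also holds among the values of $z$. Therefore $z(X)=\Xi X$ on all rungs, for some $\Xi\in\mathfrak{so}(N)$. Subtracting this rotation, we may assume that $z=0$ at all $A_j$ and $C_j$.

At $B_j$, the vector $z(B_j)$ is normal to both edges, and hence to $B_j$. The field $\zeta$ equal to $z$ at $B_j$ and to zero elsewhere is a flex, and
$$0=Q(z,\zeta)=(2\omega-\mu_B)|z(B_j)|^2=2\omega\cos^2\alpha\,|z(B_j)|^2 .$$
So $z(B_j)=0$, and in the same way $z(D_j)=0$. Thus $z$ was a rotation. This contradiction proves the claim.

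\smallskip
\emph{Step 4. Removing the degeneracy.} The null flexes of $\mathcal D$ form a finite-dimensional space. Applying Step 3 repeatedly, we find finitely many rings in disjoint shells such that the sum $\mathbf P\ge0$ of their forms vanishes on no null flex except the rotations. Subdivide the rungs at the pins, and attach the rings there, with their $\omega$ and $\mu$ multiplied by $t>0$. Each piece is in equilibrium by itself, so the union is a good framework.

By Lemma \ref{ring}, the stress form on its flexes is the direct sum of a non-degenerate form and of $Q_{\mathcal D}+t\mathbf P$. The latter acts on the flexes of the subdivided $\mathcal D$. Its determinant on the quotient by the rotations is a polynomial in $t$.

This polynomial does not vanish at $t=\mathrm i$. Indeed, let $z$ be a complex flex in the kernel of $Q_{\mathcal D}+\mathrm i\mathbf P$. Testing with $\bar z$ and taking imaginary parts gives $\mathbf P(z,\bar z)=0$. So the real and imaginary parts of $z$ lie in the kernel of $\mathbf P$, and then they are null. Hence they are rotations. Consequently, for all small $t>0$, the only null flexes of the union are rotations.

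Finally, every edge that is not part of a rung has an end where exactly two non-parallel edges meet. A self-stress vanishes on these edges. It then vanishes on the successive pieces of each rung, starting from $A_j$. By Lemma \ref{criterion}, the framework is non-degenerate. The rings have mass $O(t)$, so its measure is close to that of $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
We approximate the measure of a good non-degenerate framework. The idea is to replace each point mass by many small hanging loops.

\smallskip
\emph{Step 1. Heavy edges.} Split each vertex with $M_v>0$ into two vertices of mass zero, one on each of its edges. Join them by a new edge with transfer map $\Phi^{0,M_v}$. The resulting system is equivalent to the old one, so it is non-degenerate. Along the new edge only the component of $T$ parallel to $y_v$ varies, and it varies monotonically. By (G2), $T$ does not vanish there, and it stays within $10^\circ$ of a fixed direction in $y_v^\perp$.

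Take small $\ell,\delta>0$. Replace $\Phi^{0,M_v}$ by $\Phi^{\ell,M_v}$, and $\Phi^{l_e,0}$ by $\Phi^{l_e,\delta l_e}$. Lemma \ref{persist} gives a nearby non-degenerate equilibrium. Near each former point mass it is a $C^1$ curve whose tangent is within $11^\circ$ of a fixed direction. So it is embedded, and it satisfies (G1).

Divide all tensions by $\delta$. The old edges now have transfer maps $\Phi^{l_e,l_e}$, as required in a net. The new ones, which we call \emph{heavy}, have transfer maps $\Phi^{\ell,\kappa\ell}$, where $\kappa=M_v/(\delta\ell)$ is large. Along them, $T$ is within $15^\circ$ of $y^\perp$. As $\ell,\delta\to0$, the normalized mass distribution tends to that of the framework. We fix $\ell$ and $\delta$ small.

\smallskip
\emph{Step 2. One loop.} Fix a heavy edge, and let $K=3(\kappa-1)$. Consider two strings of unit density with the same two ends: a \emph{chord} of length $h$ and a \emph{loop} of length $Kh$. Suppose that they start at $y$ with total tension $T$, not parallel to $y$.

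Write the chord as $y+h\eta_1(t)$, $0\le t\le1$, with tension $T_1$. Write the loop as $y+h\eta_2(t)$, $0\le t\le K$, with tension $hT_2$. Then $\eta_1(0)=\eta_2(0)=0$ and
\begin{align*}
\eta_1'&=\hat T_1,& T_1'&=h\nabla w(y+h\eta_1),& T_1(0)&=T-h\vartheta,\\
\eta_2'&=\hat T_2,& T_2'&=\nabla w(y+h\eta_2),& T_2(0)&=\vartheta .
\end{align*}
The vector $\vartheta$ must be chosen so that $\eta_2(K)=\eta_1(1)$. Put $\mathbf g=\nabla w(y)$. For $h=0$, this condition says that $\vartheta$ is a critical point of
$$f(\vartheta)=\int_0^K|\vartheta+t\mathbf g|\,dt-\vartheta\cdot\hat T .$$
The function $f$ is $C^1$, convex and coercive, since $K>1$. At a minimum point, the component of $\vartheta$ normal to $\mathbf g$ is a positive multiple of that of $T$, so it is nonzero. Near such a point $f$ is smooth, with positive definite Hessian. Hence the minimum point is unique.

The implicit function theorem now gives a smooth equivariant solution $\vartheta(y,T,h)$ for small $h$, locally uniformly in $(y,T)$. Each string preserves $y\wedge T$, so the pair defines a transfer map
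\begin{equation}\label{pair}
(y,T)\mapsto(y,T)+h\big(\hat T,(1+K)\nabla w(y)\big)+O(h^2),
\end{equation}
where the remainder is estimated in $C^1$.

We record the shape of the loop at $h=0$. It is a strictly convex planar arc, which meets the chord only at its ends. Let $\mathbf t$ be the component of $T$ normal to $y$. Then $\eta_2\cdot\mathbf t$ has positive derivative.

As $K\to\infty$, the vector $\vartheta/K$ tends to $-\mathbf g/2$, the unique minimum point of $\int_0^1|\cdot+t\mathbf g|\,dt$, uniformly in $\hat T$. So the loop leaves both its ends in directions that tend to $-\hat{\mathbf g}=\hat y$. Since $\kappa$ is large, along the heavy edge these directions make angles larger than $70^\circ$ with both $T$ and $-T$.

\smallskip
\emph{Step 3. Many loops.} A \emph{cell} consists of a string of length $h$, followed by the pair of Step 2, followed by another string of length $h$. By \eqref{pair}, its transfer map is
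$$(y,T)\mapsto(y,T)+3h\big(\hat T,\kappa\nabla w(y)\big)+O(h^2).$$
Replace each heavy edge by $J$ consecutive cells, with $h=\ell/(3J)$. By Lemma \ref{euler}, the composed map converges in $C^1$ to $\Phi^{\ell,\kappa\ell}$ as $J\to\infty$. Lemma \ref{persist} gives a non-degenerate equilibrium.

Regard all the strings in the cells as edges. We obtain a net. It is non-degenerate, because the linearized equations inside a cell determine all interior unknowns from the entering data. Here we use again that $D^2f$ is invertible.

The strings of length $h$ form a curve that converges in $C^1$ to the heavy edge, and the loops lie within distance $Kh$ of it. In a ball of radius $O(Kh)$, the function $y\cdot\mathbf t$ increases strictly along this curve and along each loop. So the interior of a loop could meet only its own chord, and for small $h$ this is excluded by Step 2. Thus the net is embedded. Its angles exceed $60^\circ$, so it is admissible.

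The cells have total length $\kappa\ell$, which is the mass of the heavy edge. Hence $\nu_{\mathcal N}$ converges, as $J\to\infty$, to the normalized mass distribution of Step 1. Together with Lemma \ref{frameworks}, this proves the density statement. Both ends of every loop have valence three, which proves the last statement.
\end{proof}

\section{Proof of Proposition \ref{reduction}}\label{s5}

We use the notation of Lemma \ref{linear}. We write $A\lesssim B$ for $A\le Cd^CB$, and we let $\gamma>0$ decrease from line to line.

\smallskip
\emph{Step 1. The projected problem.} We look for $u$ such that
\begin{equation}\label{proj}
I'(u)=-\Delta u+Vu-u_+^p=\sum_{i,\alpha}c_{i\alpha}Z_{i\alpha},\qquad\int uZ_{i\alpha}=0 .
\end{equation}
By parity, $\int U_iZ_{i\alpha}=0$. Hence the constraints hold for $\widetilde W=W+\sum b_{i\alpha}Z_{i\alpha}$, with suitable $|b_{i\alpha}|\le Ce^{-d}$.

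Where $x_i$ is the nearest center, we have $W-U_i\le Ce^{-d/2}$, and therefore
$$0\le W^p-\sum_jU_j^p\le pW^{p-1}(W-U_i)\le Ce^{-2\gamma_0d}\,W .$$
Moreover, $|V-1|\le CR^{-m}\lesssim e^{-d}$ for $|x|\ge R/(2C_0)$, while $W\le Ce^{-\theta R/(2C_0)}\varpi$ for $|x|\le R/(2C_0)$. It follows that
$$\|I'(\widetilde W)\|_*\le Ce^{-2\gamma_0d}.$$
On the ball $\|\phi\|_*\le e^{-\gamma_0d}$, the map $\phi\mapsto(\widetilde W+\phi)_+^p-\widetilde W^p-p\widetilde W^{p-1}\phi$ has Lipschitz constant $o(1)$ for $\|\cdot\|_*$. Lemma \ref{linear} and the contraction principle give a unique solution $u=u_\x=\widetilde W+\phi$ of \eqref{proj} with $\phi$ in this ball. It satisfies
\begin{equation}\label{point}
|u-W|+|\nabla(u-W)|\le Ce^{-\gamma_0d}\,\varpi .
\end{equation}
This proves (a).

Exponential decay, interior estimates and uniqueness show that $u_\x$ is continuous in $\x$ with values in $H^1$. The system \eqref{proj} is of class $C^1$ in $(\x,u,c)$. Its differential in $(u,c)$ is invertible, by Lemma \ref{linear} with $q=pu_+^{p-1}$. By the implicit function theorem, $u_\x$ is $C^1$ in $\x$.

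\smallskip
\emph{Step 2. The gradient of $F$.} Introduce the convex cells
$$\Omega_i=\big\{x:\ |x-x_i|\le d^2,\quad |x-x_i|\le|x-x_j|\ \text{ for all }j\big\}.$$
Differentiating the constraints in \eqref{proj} with respect to $x_i$, we find the exact formula
\begin{equation}\label{grad}
\nabla_{x_i}F=-\sum_\alpha c_{i\alpha}\int Z_{i\alpha}\nabla u=-\int_{\Omega_i}I'(u)\nabla u .
\end{equation}
By \eqref{point}, the matrix $\big(\int Z_{i\alpha}\partial_{\alpha'}u\big)_{\alpha,\alpha'}$ is close to a positive multiple of the identity. So all the $c_{i\alpha}$ vanish at a critical point of $F$. Testing the equation with the negative part of $u$ and using the strong maximum principle, we obtain (b).

\smallskip
\emph{Step 3. The forces as fluxes.} Let $\overline V=a|x|^{-m}+V_1$ and
$$\mathcal T(u)=\Big(\frac{|\nabla u|^2+u^2}2-\frac{u_+^{p+1}}{p+1}\Big)\mathrm{Id}-\nabla u\otimes\nabla u .$$
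Then $\operatorname{div}\mathcal T(u)=(-\Delta u+u-u_+^p)\nabla u$. With $\mathbf n$ the outer normal, \eqref{grad} becomes the local Pohozaev identity
\begin{equation}\label{poho}
\nabla_{x_i}F=\int_{\Omega_i}\Big(\frac12u^2\nabla\overline V-V_2\,u\nabla u\Big)-\int_{\partial\Omega_i}\Big(\mathcal T(u)\mathbf n+\frac12\overline Vu^2\mathbf n\Big).
\end{equation}
On $\Omega_i$ we have
\begin{equation}\label{cell}
|u|+|\nabla u|\le C\varpi\lesssim e^{-(1-\theta)|x-x_i|},\qquad |u-U_i|\le Ce^{-\gamma_0d}.
\end{equation}
Recall that $a_0R^{-m-1}=\tau/n$ and $R=e^{(1/m+o(1))d}$. By \eqref{H} and \eqref{cell}, the first integral in \eqref{poho} equals
$$a_0\nabla w(x_i)+O\Big(\frac\tau n\,e^{-\gamma d}\Big).$$
The spherical part of $\partial\Omega_i$ contributes $\lesssim e^{-d^2}$, which is absorbed in this error.

The rest of $\partial\Omega_i$ consists of faces $\Omega_i\cap\Omega_j$, with $|x_i-x_j|\le2d^2$. Let $\mathcal F_{ij}$ be the part of the last integral in \eqref{poho} taken over such a face. The key point is that
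$$\mathcal F_{ji}=-\mathcal F_{ij}.$$
On every face, the term $\overline Vu^2$ contributes $\lesssim e^{-(2-\theta)d}$. If $i\not\sim j$, the face lies at distance at least $(1+\beta)d/2$ from $x_i$. Since $\theta\le\beta/4$, we get
\begin{equation}\label{far}
|\mathcal F_{ij}|\lesssim e^{-(1-\theta)(1+\beta)d}\le e^{-(1+\beta/2)d}.
\end{equation}

Now let $i\sim j$. Let $\Pi$ be the hyperplane bisecting $x_i$ and $x_j$, and let $\Sigma\subset\Pi$ be the disc of radius $d/5$ around their midpoint. By (X2), every other center is at distance at least $\frac{\sqrt3}2d-C$ from the midpoint, and hence at least $0.6\,d$ from $\Sigma$. On $\Sigma$ we have $|x-x_i|\le0.54\,d$, so $\Sigma$ lies in the face. By \eqref{point}, the function $\psi=u-U_i-U_j$ satisfies on $\Sigma$
$$|\psi|+|\nabla\psi|\lesssim e^{-0.6d}+e^{-\gamma_0d-(1-\theta)d/2}\lesssim e^{-d/2-\gamma d},$$
while $U_i+U_j\le Ce^{-d/2}$ there. On $\Pi\setminus\Sigma$ we have $|x-x_i|\ge0.53\,d>(1+\beta)d/2$, so this part is estimated as in \eqref{far}. Let $H$ be the half-space bounded by $\Pi$ that contains $x_i$. Up to an error $O(\tau e^{-\gamma d})$, the flux $\mathcal F_{ij}$ therefore equals
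$$\int_\Pi\mathcal T(U_i+U_j)\mathbf n=\int_H\big(U_i^p+U_j^p-(U_i+U_j)^p\big)\nabla(U_i+U_j).$$
In $H$ we have $U_j\le U_i$. Since $|\nabla U|\le CU$, the last integrand is
$$-U_j\nabla(U_i^p)+O\big((U_iU_j)^{1+2\gamma_0}\big).$$
Outside $H$, the term $U_j\nabla(U_i^p)$ is itself $O((U_iU_j)^{1+2\gamma_0})$. Moreover, $\int(U_iU_j)^{1+2\gamma_0}\lesssim e^{-(1+2\gamma_0)d}$. Hence
\begin{equation}\label{near}
\mathcal F_{ij}=-\int_{\R^N}U_j\nabla(U_i^p)+O(\tau e^{-\gamma d})=\nabla_{x_i}\Psi(|x_i-x_j|)+O(\tau e^{-\gamma d}).
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} By \eqref{poho}, \eqref{far} and \eqref{near},
$$\nabla_{x_i}(F-F_0)=f_i+\sum_jG_{ij},\qquad |f_i|\le\frac\tau n\,e^{-\gamma d},\qquad|G_{ij}|\le\tau e^{-\gamma d}.$$
Here $G_{ij}=-G_{ji}$, and $G_{ij}=0$ unless $|x_i-x_j|\le2d^2$. Therefore
$$D(F-F_0)\,\zeta=\sum_if_i\cdot\zeta_i+\sum_{i<j}G_{ij}\cdot(\zeta_i-\zeta_j).$$
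By (X3), each difference $\zeta_i-\zeta_j$ that occurs is a sum of at most $C_0d$ terms $\pm\nabla_b\zeta$. By (X2), each bond is used by at most $Cd^C$ pairs. Decreasing $\gamma$ once more, we obtain (c). \qed

\end{document}
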